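# Gumbel law, Poisson statistics and the sharp tail at the edge of narrow random band matrices

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $H$ be a Hermitian matrix indexed by $\mathbb Z/N\mathbb Z$, with $H_{xy}=0$ unless $0<|x-y|\le W$. The remaining entries are independent up to symmetry, and $\sqrt{2W-1}\,H_{xy}$ is uniform on $\{\pm1\}$ ($\beta=1$) or on the unit circle ($\beta=2$). Write $\lambda_1\ge\lambda_2\ge\cdots$ for the eigenvalues and $u_j$ for unit eigenvectors. Put $S_{xy}=(2W)^{-1}\mathbf 1(0<|x-y|\le W)$.

### Previous results

Sodin [S] proved that the edge statistics are of Airy type when $W\gg N^{5/6}$. For $1\ll W\ll N^{5/6}$ he proved a law of large numbers, including convergence of means [S, Theorem 1.2 and §7]. At continuity points of a limit $\sigma_\beta$,
$$\frac{W^{6/5}}N\,\mathbb E\#\{j:\lambda_j>2-xW^{-4/5}\}\longrightarrow\sigma_\beta(x).\tag{1.1}$$
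He also showed that $\sigma_\beta(-x)\le Ce^{-cx^{5/4}}$. He noted that this bound does not yield a limit law for $\lambda_1$, and asked for the precise tail and for that law [S, §9, III].

Liu and Zou extended his results to the critical regime, to higher dimensions, and to general profiles and entries [LZ1, LZ2]. Below the threshold they prove a factorisation of moments that suggests Poisson statistics, and they observe the Gumbel law numerically. Yang and Yin [YY] proved edge delocalisation above the threshold. Drogin [D] proved localisation on the scale $W^2$, and Fan and Zou [FZ] proved bulk Poisson statistics for $W^2\ll N/\log N$.

In physics, the edge scaling goes back to Silvestrov [Si]. Conditionally on a conjectured link with Painlevé I, Fyodorov and Le Doussal [FL] predict that $-\log\sigma_2(-x)\sim\frac{8\sqrt3}5x^{5/4}$. To my knowledge, neither this tail nor a limit law for $\lambda_1$ below the threshold has been proved.

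### New results

Set
$$c_\beta=\frac{4\sqrt3}{5}\beta,\qquad \Lambda=\log\frac N{W^{6/5}},\qquad \delta_N=\Big(\frac{\Lambda}{c_\beta W}\Big)^{4/5},\qquad \xi_N=\frac W{\sqrt3\,\delta_N^{1/4}}.$$

**Theorem 1.** There is an absolute constant $C_0$ with the following property. Suppose $W\ge(\log N)^{C_0}$ and $W/N^{5/6}\to0$. Then there are deterministic numbers $b_N=2+(1+o(1))\delta_N$ and random sites $x_j$ such that:

**(a)** The points $\big(x_j/N,\ \frac{5\Lambda}{4\delta_N}(\lambda_j-b_N)\big)$ converge in law, on $(\mathbb R/\mathbb Z)\times(-\infty,\infty]$, to the Poisson process of intensity $du\,e^{-t}dt$. In particular,
$$\mathbb P\Big(\lambda_1\le b_N+\frac{4\delta_N}{5\Lambda}\,t\Big)\longrightarrow \exp(-e^{-t}).$$

**(b)** For each fixed $j$, in probability,
$$\sum_x\Big|(S|u_j|^2)(x)-\frac1{2\xi_N}\operatorname{sech}^2\frac{|x-x_j|}{\xi_N}\Big|\longrightarrow0 .$$

**Theorem 2.** For $\beta=1,2$, $\ \lim_{x\to\infty}x^{-5/4}\log\sigma_\beta(-x)=-c_\beta$.

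The condition $W=o(N^{5/6})$ has no logarithmic loss. The centring $b_N$ is defined as a quantile and is computed only to first order. For $\beta=2$, Theorem 2 is the prediction of [FL].

**Method.** Moment bounds in the style of [FS, S] control the resolvent even on exponentially rare events. Integration by parts, as in [KKP], is then applied under a tilted measure (compare [GH]). It shows that the density of an outlying eigenvector solves $-\frac16Q''+2\kappa Q=Q^2$ and that the outlier is isolated. The mass of $Q$ determines the derivative of the rate function. Dumaz and Labbé [DL] obtained an analogous picture for the white-noise Schrödinger operator by other means.

## 2. Moment bounds

Throughout, $W\to\infty$, and $K\to\infty$ is an even integer with $K\le W^\gamma$. The small absolute constant $\gamma$ is fixed in §4. Put
$$n=(W/K)^{2/5},\qquad \ell=W\sqrt n=Kn^3,\qquad \mathcal H=n^2(H-2).$$
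We consider $H$ on a circle of any size $L\ge\ell$. The eigenvalues of $\mathcal H$ are $s_1\ge s_2\ge\cdots$. Vectors are real when $\beta=1$, and $P_B$ is the coordinate projection onto $B$.

Write $Y=\mathcal O(b)$ if $\|Y\|_{L^{AK}}\le C_Ab$ for every fixed $A$ and all large $W$. This notation respects sums and products. If $Y=\mathcal O(1)$, then by the Markov and Hölder inequalities:

* for every $A$ there is $C$ with $\mathbb P(|Y|>C)\le e^{-AK}$;
* each fixed moment of $Y$ is bounded under any probability measure of density at most $e^{CK}$.

We use the random walk estimates of [S, Propositions 3.1 and 3.3]. First,
$$S^l(x,y)\le C(W\sqrt l)^{-1}e^{-c|x-y|^2/(lW^2)}+C/L.\tag{2.1}$$
Second, if $L\gg\ell$, $l\asymp n$ and $|x-y|=O(\ell)$, then $S^l(x,y)$ is asymptotic to the Gaussian density of variance $lW^2/3$.

Diameters of paths are measured after lifting to $\mathbb Z$. If $d_l$ is the diameter of the $S$-walk $X$ up to time $l$, then
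$$\mathbb E_xe^{d_l/\ell}\le Ce^{Cl/n},\qquad \mathbb E_x[e^{d_l/\ell};X_l=y]\le \frac{Ce^{Cl/n}}{W\sqrt l}.\tag{2.2}$$
Doob's inequality gives the first bound, even with $2d_l$. For the second, split the walk into halves of diameters $d',d''$. Use $e^{d_l/\ell}\le e^{2d'/\ell}+e^{2d''/\ell}$, and in each term apply (2.1) to the other half.

Let $U_j=U_j(H/2)$ be the Chebyshev polynomial of the second kind, and let $V_j=U_j-(2W-1)^{-1}U_{j-2}$. Then $(V_j)_{xy}$ is the sum of $H_{x_0x_1}\cdots H_{x_{j-1}x_j}$ over non-backtracking paths from $x$ to $y$ [S, Lemma 2.1 and §8]. Also $U_j=\sum_{i\ge0}(2W-1)^{-i}V_{j-2i}$. Let $V_j^D$ be the Hermitian matrix obtained by keeping only the paths of diameter at least $D\ell$.

**Lemma 3.** Let $R\ge1$ and $D\geq 0$, let $r\ge K$ be even, and let $|B|\le4K$. Put $q=\sum_{1\le j\le Rn}c_jV_j^D$ with $c_j\in[-1,1]$, and $\Xi=\exp(CR^{5/3}(r/K)^{2/3})$. Then
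$$\text{(a)}\ \ \mathbb E\operatorname{tr}[(P_Bq)^r]\le(\Xi/n)^r,\qquad \text{(b)}\ \ \mathbb E(\operatorname{tr}P_Bq)^r\le(\Xi\sqrt K/n)^r,$$
$$\text{(c)}\ \ \mathbb E\operatorname{tr}q^r\le (L/\ell)\,(\Xi n^2e^{-D/2})^r .$$

*Proof.* Expand into $r$ paths. They bound $F$ polygons with $r$ marked corners in total, where $F=1$ in (a) and (c), and $F=r$ in (b). A term has zero mean unless every edge is used an even number of times. We therefore get an upper bound by summing over pairings of the sides.

A pairing glues the polygons into a map on a closed surface, possibly disconnected or non-orientable. No unmarked vertex has degree one, since the paths do not backtrack. Erase the unmarked vertices of degree two. This leaves a *skeleton* with edge lengths $l_e\ge1$ and $\sum l_e\le rRn$.

Suppose the skeleton has $r'$ marked vertices, $v$ unmarked vertices, $v+\mathsf c$ edges, $k$ components and total Euler genus $h$. Put $t=r+F-2k+h$. Euler's formula and the degree bound $2(v+\mathsf c)\ge3v+r$ give
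$$\mathsf c=t-(r-r'),\qquad v\le2\mathsf c-r .$$
Hence $r\le2t$ and there are at most $3t$ edges. Also $h\le t\le 3rRn$.

*Weight of a skeleton in (a) and (b).* Choose a spanning forest with one marked vertex in each tree. It has $v$ edges. Sum over positions using (2.2), with the first bound on the forest and the second elsewhere.

To sum over lengths, insert the factor $e^{\mu(rRn-\sum l_e)}\ge1$, where $\mu=t/(rRn)\le3$. The weight is then at most
$$C^te^{CrR}K^{r'}\mu^{-v}(W\sqrt\mu)^{-\mathsf c}\le C^te^{CrR}(K/n)^rK^{-t}(rR/t)^{5t/2}.\tag{2.3}$$
Here we used $W\mu^{5/2}=K(t/rR)^{5/2}$ and $\max(1,t/r)^{4r}\le C^t$.

*Number of skeletons.* There are at most $C^{m}h_0!$ connected rooted maps with $m$ edges and Euler genus $h_0$. Indeed, choose a spanning tree and a disjoint dual spanning tree. The map consists of a plane tree, $h_0$ further edges forming with it a one-face map, and non-crossing chords in that face.

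Let $k_1$ be the number of non-planar components, and put $a=r-k+k_1$. Labelling the faces and forgetting the order of the components costs $F!/k!$. So the number of skeletons with given $t$ and $a$ is at most
$$C^tF^{F-k}t^{h-k_1}\le C^tt^{t-a}\le C^tt^tK^{-a}.$$
If $F=1$, then $a\ge r-1$. In (b), each planar component has at least two faces, since a tree with one marked corner has an unmarked leaf. Hence $a\ge r/2$. Multiplying by (2.3) and summing over $t$ proves (a) and (b), because
$$\sum_t\big(C(rR)^{5/2}K^{-1}t^{-3/2}\big)^t\le\exp\big(C(rR)^{5/3}K^{-2/3}\big).$$

For (c), use a spanning tree in place of the forest. This replaces $K^{r'}$ in (2.3) by
$$L(W/\sqrt\mu)^{r'-1}\le(L/\ell)(2R)^rK^{r'}n^{3r}.$$
Each skeleton edge is traversed twice, so the diameters of the edges sum to at least $rD\ell/2$. Thus (2.2) also yields the factor $e^{-rD/2}$. ∎

With $j=\lfloor n\rfloor$, define
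$$\mathcal T=\tau(\mathcal H)=\frac{U_jU_{j+1}}{(j+1)(j+2)}=\frac{\sum_{i=0}^jU_{2i+1}}{(j+1)(j+2)} .$$
We have $\tau\le1$ on $(-\infty,0]$. On $[0,\infty)$, $\tau$ increases and converges locally in $C^1$ to $s^{-1}\sinh^2\sqrt s$.

Let $\mathcal T_D$ be the part of $\mathcal T$ coming from paths of diameter less than $D\ell$, so that $\mathcal T_0=0$. Lemma 3(c) gives, for integers $A\ge1$,
$$\mathbb E\operatorname{tr}(\mathcal T-\mathcal T_D)^{AK}\le(L/\ell)(C_Ae^{-D/2})^{AK}.\tag{2.4}$$
Define $\hat\kappa\ge0$ by $\max(\|H\|,2)=2\cosh(\hat\kappa/n)$. Since $U_j(\cosh x)\ge\frac{j+1}4e^{jx/2}$, for $L\le e^{2K}\ell$ we obtain
$$\|\mathcal T-\mathcal T_D\|=\mathcal O(e^{-D/2}),\qquad e^{\hat\kappa}=\mathcal O(1).\tag{2.5}$$

## 3. Resolvent estimates on a short circle

In §§3–7 the circle is *short*, meaning that $T=L/\ell$ lies in $[\log K,\log^5K]$. We measure position in units of $\ell$. Thus $\int f=\ell^{-1}\sum_xf_x$, and $\|f\|_p$ is the corresponding norm. The norm $\|u\|$ is Euclidean.

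With $\mu_{sc}$ the semicircle law, put
$$\omega=(1+|\mathcal H|)^{-1},\qquad \|u\|_*=\|\omega^{-1/2}u\|,\qquad \mathcal G(z)=(z-\mathcal H)^{-1},$$
$$\mathsf m(z)=\int\frac{\mu_{sc}(dx)}{2+z/n^2-x}=1-\frac{\sqrt z}n+O(n^{-2}),\qquad \mathcal E(z)=n^3\mathcal G(z)-n\,\mathsf m(z).$$
Here $z$ is bounded, $\operatorname{Re}z\ge0$, and $\mathsf y=|\operatorname{Im}z|$. Note that $\|\omega^{-1}\mathcal G\|\le C/\mathsf y$.

Partition the circle into intervals of length between $Kn$ and $2Kn$, called *cells*. For a cell $c$ and a set $B$, let
$$Z_c=n^2\|P_c\,\omega P_c\|,\qquad [A]_B=|B|^{-1}\Big(\sum_{x\in B}|A_{xx}|+\|P_BAP_B\|_{HS}\Big).$$

**Lemma 4.** We have $Z_c=\mathcal O(1)$. If $B$ is a union of at most two cells, then $[\mathcal E(z)]_B=\mathcal O(\mathsf y^{-C_M}\log^{-M}K)$ for every $M$.

*Proof.* Take $q$ as in Lemma 3, with $D=0$. Cut $B$ into $O(n)$ pieces of size between $K$ and $2K$.

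On a piece, $\sum|q_{xx}|$ is at most twice the maximum of $|\operatorname{tr}P_{B'}q|$ over its at most $4^K$ subsets $B'$. This maximum costs a factor at most $4$ in $L^r$. On a pair of pieces, the Hilbert–Schmidt norm is at most $2\sqrt K$ times the operator norm. Hence, in $L^r$,
$$\|P_BqP_B\|\le C\Xi,\qquad [nq]_B\le C\Xi K^{-1/2}.\tag{3.1}$$

Let $t=(\log K)^{1/15}$ and $\zeta=1-it\operatorname{sgn}\operatorname{Im}z$, and put
$$F_z(s)=\frac{1-e^{\zeta(s-z)}}{z-s}.$$
For real $s$,
$$|(z-s)^{-1}-F_z(s)|\le\mathsf y^{-1}e^{-t\mathsf y}e^s,\qquad (1+|s|)^{-1}\le CF_0(s).\tag{3.2}$$
For $F=F_z$ or $F=\exp$, expand $F(\mathcal H)=\sum c_jU_j$, where
$$c_j=\frac1{\pi i}\int_{-\pi}^{\pi}F\big(2n^2(\cos\phi-1)\big)e^{i(j+1)\phi}\sin\phi\,d\phi .$$

Shift the contour to $\phi=x+ib/n$, with $b_0\le b\le n$ and $b_0$ a large constant. There the argument $s$ of $F$ satisfies
$$|s|\ge b^2,\qquad \operatorname{Re}s\le Cb^2-cn^2x^2,\qquad |\operatorname{Im}s|\le Cbn|x|.$$
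The term $(z-s)^{-1}$ integrates to zero, as one sees by shifting further to $i\infty$. Therefore
$$n^2|c_j|\le\exp(C|\zeta|^2b^2-jb/n).$$

For $j\le n^2$, take $b=b_0+(j/n)^{3/4}$ and group the terms with $(R-1)n<j\le Rn$. We have
$$\sum_{R\ge1}\exp\big(C|\zeta|^2R^{3/2}-cR^{7/4}+C_AR^{5/3}\big)\le\exp(C'_A|\zeta|^{14}).$$
The right side is $K^{o(1)}$, and is bounded if $\zeta=1$. So Lemma 3(a) and (3.1) apply to $n^2\sum_{1\le j\le n^2}c_jU_j$ with this quantity in place of $\Xi$. Passing from $U_j$ to $V_j$ adds only a negligible scalar of size $K^{o(1)}/W$.

For $j>n^2$, take $b=n^{3/4}$. On the event $\hat\kappa\le\sqrt n$ we have $\|U_j\|\le(j+1)e^{j/\sqrt n}$, so these terms sum to at most $e^{-n}$. The complementary event has indicator $\mathcal O(e^{-\sqrt n})$ by (2.5). On it we use the trivial bounds $Z_c\le n^2$ and $\|\mathcal E\|\le Cn^3/\mathsf y$.

Finally, $c_0$ is the semicircle average of $F$. It is $O(n^{-2})$ for $F_0$, which proves $Z_c=\mathcal O(1)$ by (3.2). It is $O(n^{-3})$ for $\exp$. Hence, on $\{\hat\kappa\le\sqrt n\}$, the compression of $n^3e^{\mathcal H}$ to two pieces has norm $\mathcal O(1)$. Now (3.2) gives
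$$[\mathcal E]_B=\mathcal O\big(K^{-1/3}+\mathsf y^{-1}e^{-t\mathsf y}\big),$$
which implies the claim. ∎

For $\varphi\in C_c^\infty(0,\infty)$, the Helffer–Sjöstrand formula provides a measure $\nu$ with compact support in $\{\operatorname{Re}z>0\}$. It satisfies $\int\mathsf y^{-M}d|\nu|<\infty$ for all $M$, and
$$\int\frac{a(z)}{z-s}\,d\nu(z)=a(s)\varphi(s)$$
for real $s$ and every $a$ analytic in that half-plane.

Let $k_\varphi$ count the eigenvalues of $\mathcal H$ in $\operatorname{supp}\varphi$. Apply this formula to a smooth majorant of $\mathbf 1_{\operatorname{supp}\varphi}$; the analytic term $\mathsf m$ contributes zero. Using also $\omega^2\le C|\operatorname{Im}\mathcal G(1+i)|$, Lemma 4 gives
$$k_\varphi=\mathcal O(K\log^{-M}K),\qquad \operatorname{tr}\omega^2=\mathcal O(KT).\tag{3.3}$$

Put $\rho_u=\ell|u|^2$, and let $\bar\rho_u$ be its average on cells. Regard $Z$ as a function on the circle. Then $\bar\rho_u\le Z\|u\|_*^2$, and $\mathcal Z:=1+\|Z\|_K=\mathcal O(1)$. Splitting according to whether $Z\le2\mathcal Z$ gives
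$$\int Z\bar\rho_u\le C\mathcal Z^2\|u\|_*^2,\qquad \|\bar\rho_u\|_2\le C\mathcal Z\|u\|_*^2 .\tag{3.4}$$

Write $c\sim c'$ for cells at distance at most $W$, and $\operatorname{Av}_{c'\sim c}$ for the average over such $c'$. On a cell $c$, Cauchy–Schwarz gives
$$S(\ell|a||b|)\le C\operatorname{Av}_{c'\sim c}(\bar\rho_a\bar\rho_b)^{1/2}\le C\|a\|_*\|b\|_*\operatorname{Av}_{c'\sim c}Z_{c'}.\tag{3.5}$$
Together with (3.4), this yields
$$\|S(\ell|a||b|)\|_2\le C\mathcal Z\|a\|_*\|b\|_*,\qquad \ell\sum_{x,y}S_{xy}|a_xb_xa'_yb'_y|\le C\mathcal Z^2\|a\|_*\|b\|_*\|a'\|_*\|b'\|_* .\tag{3.6}$$

## 4. Integration by parts

Let $H'$ be an independent copy of $H$, with expectation $\mathbb E'$. Let $\partial_A$ denote differentiation along $\mathcal H+tA$. For a smooth Hermitian matrix function $Y$ of $H$, real if $\beta=1$, define
$$\mathfrak D(Y)=n\operatorname{tr}(HY)-n^3\,\mathbb E'\operatorname{tr}(H'\partial_{H'}Y),$$
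$$\mathcal X(Y)=\ell\,\mathbb E'[H'\operatorname{tr}(H'Y)]=\frac2\beta\,\frac{2W}{2W-1}\,\ell\,S\circ Y,$$
where $\circ$ is the entrywise product. For a scalar function $\Phi$,
$$\mathfrak D(\Phi Y)=\Phi\,\mathfrak D(Y)-K^{-1}\partial_{\mathcal X(Y)}\Phi.\tag{4.1}$$
Odd moments of the entries vanish, so Taylor expansion in each entry gives
$$|\mathbb E\,\mathfrak D(Y)|\le CnW^{-2}\sum_{0<|x-y|\le W}\mathbb E\sup|\nabla_{xy}^3Y_{yx}|.\tag{4.2}$$
The derivatives are with respect to the entry $H_{xy}$, and the supremum is over $|H_{xy}|\le(2W-1)^{-1/2}$.

Fix $E>0$ and $\varphi\in C_c^\infty(0,\infty)$. Put
$$\kappa=\sqrt E,\qquad \mathcal L=(n+\kappa)-(n-\kappa)S.$$
For a real function $f$, viewed as a diagonal matrix, let
$$Y_{f,w}=\tfrac12(fww^*+ww^*f),\qquad \Gamma(v,w)_x=\ell^2\sum_yS_{xy}\operatorname{Re}(\bar v_xw_x\bar w_yv_y).$$
Then $\mathcal X=\mathcal X(Y_{f,w})$ satisfies
$$\langle v,\mathcal Xv\rangle=\big(\tfrac2\beta+o(1)\big)\int f\,\Gamma(v,w),\qquad \|\omega^{1/2}\mathcal X\omega^{1/2}\|_{HS}\le C\mathcal Z^2\|f\|_\infty\|w\|_*^2.\tag{4.3}$$
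For the second bound, the block $P_c\mathcal XP_{c'}$ contributes at most
$$C\frac{Kn}W\|f\|_\infty\sqrt{Z_cZ_{c'}}\,\|P_cw\|\|P_{c'}w\|.$$
Sum this over $c\sim c'$ and use (3.4).

**Lemma 5.** There is $\mathcal Y=\mathcal Y(H)$, with $\mathcal Y=\mathcal O(\log^{-M}K)$ for all $M$, for which the following holds. If $f$ and $g$ are held fixed and $w=\varphi(\mathcal H)g$, then
$$\Big|\mathfrak D(Y_{f,w})-\int\rho_w\,\mathcal Lf\Big|\le C\|f\|_\infty\|w\|\big(\|(\mathcal H-E)w\|+\mathcal Y\|\omega g\|\big).$$

*Proof.* Put
$$\mathcal S[B]=\mathbb E'H'BH'=\tfrac{2W}{2W-1}\big(\operatorname{diag}(S\operatorname{diag}B)+\mathbf 1_{\beta=1}S\circ B^{\mathsf T}\big).$$
Since $n^3\partial_{H'}w=\int(n\mathsf m+\mathcal E)H'\mathcal Gg\,d\nu$, the subtracted term in $\mathfrak D$ equals
$$\operatorname{Re}\int\Big(\langle fw,\mathcal S[n\mathsf m+\mathcal E]\mathcal Gg\rangle+\langle w,\mathcal S[f(n\mathsf m+\mathcal E)]\mathcal Gg\rangle\Big)d\nu .$$
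Leave aside the terms containing $\mathcal E$. Up to $O(n\|f\|_\infty\|w\|^2/W)$, what remains of $\mathfrak D$ is
$$n\operatorname{Re}\langle fw,(H-\mathsf m(\mathcal H))w\rangle-n\operatorname{Re}\langle(Sf)w,\mathsf m(\mathcal H)w\rangle .$$
On $\operatorname{supp}\varphi$ we have $n\mathsf m(s)=n-\kappa+O(|s-E|+1/n)$. This gives $\int\rho_w\mathcal Lf$ with an admissible error.

For the terms containing $\mathcal E$, apply Cauchy–Schwarz on pairs of cells, and use $\|P_cw\|^2\le Cn^{-2}Z_c\|w\|^2$. Each integrand is at most
$$C\|f\|_\infty\|w\|\,\|\mathcal Gg\|\Big(n^{-2}\sum_cZ_c\operatorname{Av}_{c'\sim c}[\mathcal E]_{c\cup c'}^2\Big)^{1/2}.$$
There are at most $Tn^2$ cells, and $\|\mathcal Gg\|\le C\|\omega g\|/\mathsf y$. Lemma 4 completes the proof. ∎

To control (4.2), put $\sigma=W^\gamma$ and consider the condition
$$\max\Big(\max_cZ_c,\ \operatorname{tr}\omega^2,\ \|\omega g\|,\ n\max_x|(\mathcal G(i)g)_x|\Big)\le\sigma^2.\tag{4.4}$$
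It implies $|u_x|\le\sigma\|u\|_*/n$ for every vector $u$.

**Lemma 6.** Assume (4.4), freeze $\omega$ and $\|\cdot\|_*$, and vary one entry as in (4.2). The derivatives of order $0$ to $3$ of $\varphi(\mathcal H)g$ have $*$-norm at most $\sigma^C$. Those of $\omega^{-1/2}\varphi(\mathcal H)\omega^{-1/2}$ have norm at most $\sigma^C$. The exponent is absolute, and $\varphi$ may depend on $W$ provided its support stays in a fixed compact set and $\|\varphi^{(j)}\|_\infty\le C_jK^{j+1}$.

*Proof.* A derivative in the entry is $\partial_\Delta$, where $\Delta$ has two non-zero entries, of modulus $n^2$. By (4.4),
$$\|\omega^{1/2}\Delta\omega^{1/2}\|\le2\sigma^2,\qquad\|\omega^{1/2}\Delta\mathcal G(i)g\|\le2\sigma^3.$$
The varied matrix is $\mathcal H+t\Delta$ with $|t|\le CW^{-1/2}$. Let $\tilde{\mathcal G}$ be its resolvent.

A Neumann series gives $\|\omega^{-1/2}\tilde{\mathcal G}(i)\omega^{-1/2}\|\le C$. Two applications of the resolvent identity then give $\|\omega^{-1/2}\tilde{\mathcal G}(z)\omega^{-1/2}\|\le C/\mathsf y$. Hence
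$$\tilde{\mathcal G}(z)g-\mathcal G(i)g=\tilde{\mathcal G}(z)(i-z+t\Delta)\mathcal G(i)g$$
has $*$-norm at most $\sigma^C/\mathsf y$. Insert these bounds into $\int\tilde{\mathcal G}\Delta\tilde{\mathcal G}\cdots\Delta\tilde{\mathcal G}\,d\nu$. At order zero, use also $\int d\nu=0$. ∎

In both applications below, Lemma 6 gives $\sup|\nabla^3_{xy}Y_{yx}|\le\sigma^Cn^{-2}B$ on the event (4.4), for a suitable random variable $B$. That event then contributes to (4.2) at most
$$CT\sigma^Cn^{-1/2}\,\mathbb EB=o(\mathbb EB),\tag{4.5}$$
provided $\gamma$ is small enough. We fix such a $\gamma$.

## 5. The eigenvector equation

Let $J_W(s)=-K^{-1}\log\mathbb P(s_1\ge s)$. By Helly's theorem, we may pass to a subsequence along which $J_W$ converges at continuity points to a non-decreasing, left-continuous function $J:(0,\infty)\to[0,\infty]$. In particular, $J$ is lower semicontinuous.

Call $(E,\theta)$ a *support pair* if $E,\theta>0$, $J(E)<\infty$, and
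$$J(s)\ge J(E)+\theta(s-E)-C(s-E)^2\quad\text{for $s$ near }E .$$
Fix a support pair, and put $\vartheta=2\theta/\beta$ and
$$\mathcal K=\mathcal L^{-1}S=\frac1{n+\kappa}\sum_{j\ge0}\Big(\frac{n-\kappa}{n+\kappa}\Big)^jS^{j+1}.$$
By (2.1) and the local limit theorem, the kernel $\mathsf k_W$ of $\mathcal K$ with respect to $\int$ converges uniformly to the Green function $\mathsf k$ of $2\kappa-\frac16\partial^2$ on $\mathbb R$. Also $\mathsf k_W\ge0$ and $\mathcal K1=1/(2\kappa)$. So $\mathcal K$ is uniformly bounded from $L^p$ to $L^{p'}$ for $p\le p'$. Define
$$\mathsf r=S\rho_w-\vartheta\,\mathcal K\Gamma(v,w),\qquad \mathcal R(v,w)=\|\mathsf r\|_2^2+\Big(\int\mathsf r\Big)^2 .$$

**Proposition 7.** For each $\epsilon>0$ there is $\alpha>0$ such that, for large $W$, the following holds outside an event of probability at most $e^{-K(J(E)+\alpha)}$. For all unit vectors $v,w$ in the spectral subspace of $\mathcal H$ for $[E-\alpha,E+\alpha]$, we have $\mathcal R(v,w)\le\epsilon$.

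*Proof.* Suppose not. Then along a subsequence there are numbers $\alpha\to0$ for which the conclusion fails with probability at least $e^{-K(J(E)+\alpha)}$.

Choose integers $p=o(K)$ with $p\ge K\alpha+K/\log K$, and so large that
$$\mathbb P(s_1\ge s)\le\exp\big(p-K[J(E)+\theta(s-E)-C(s-E)^2]\big)\tag{5.1}$$
in a fixed neighbourhood of $E$. Monotonicity of $J_W$ allows this. Put $\eta=\sqrt{p/K}$.

*Step 1: a weight.* Take $0\le\varphi\le1$ with $\varphi=1$ near $E$. Let $g,g'$ be Gaussian vectors of density proportional to $e^{-p\|g\|^2}$, independent of each other and of $H$. Set
$$v=\varphi(\mathcal H)g,\qquad w=\varphi(\mathcal H)g',\qquad \mathcal A=\langle v,(\mathcal H-E)v\rangle.$$
Let $\chi_0\in C_c^\infty(-2,2)$ satisfy $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. Define
$$\chi=\chi_0\Big(\frac{\mathcal A}\eta\Big)\Big(1-\chi_0\Big(\frac{4\mathcal R}\epsilon\Big)\Big)\prod_{u=v,w}\chi_0\Big(\frac{\|u\|^2-1}\eta\Big)\chi_0\Big(\frac{\|(\mathcal H-E)u\|^2}\eta\Big),\qquad \Phi=\chi^pe^{K\theta\mathcal A}.$$

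Let $\Pi$ be the spectral projection for $\operatorname{supp}\varphi$. At least half of the failure event, in probability, also satisfies $\mathcal Z\le C$ and $k_\varphi\le K/\log^2K$. On that part, suppose $\Pi g$ and $\Pi g'$ lie within $1/K$ of a violating pair. Then $\chi=1$ by (3.6), and $|\mathcal A|\le C\eta^2$. The conditional probability of this is at least $K^{-Ck_\varphi}e^{-Cp}$. Hence
$$\mathbb E\Phi\ge e^{-KJ(E)-Cp}.$$

Let $\Psi(H)$ be the supremum of $e^{K\theta\mathcal A}$ over all vectors $v$ with $|\mathcal A|\le3\eta$ and $|\|v\|^2-1|\le3\eta$, or $0$ if there are none. Such a vector forces $s_1\ge E+\mathcal A-C\eta^2$. Summing (5.1) over a grid of mesh $\eta^2$ gives $\mathbb E\Psi\le e^{-KJ(E)+Cp}$. So $\mathbb E\Psi\le e^{C_1p}\mathbb E\Phi$ for some constant $C_1$.

Put $\hat\Phi=\Phi+e^{-C_1p}\Psi$, so that $\mathbb E\hat\Phi\le2\mathbb E\Phi$. Distinguishing whether $\chi\ge e^{-C_1}/2$, we find
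$$(\chi+1/K)^{p-3}e^{K\theta\mathcal A}\le C\hat\Phi\qquad\text{if }|\mathcal A|\le 3\eta\text{ and }|\|v\|^2-1|\le3\eta.\tag{5.2}$$

*Step 2: bounds under the tilt.* Let $\hat{\mathbb P}$ have density proportional to $\hat\Phi$. This density is at most $e^{CK}$. Call a variable *tame* if each of its fixed moments under $\hat{\mathbb P}$ is bounded. Every $\mathcal O(1)$ variable is tame.

We have $\hat\Phi\le2\Psi$ and $\mathbb E[\|\Pi g\|^{2p}\mid H]\le C^p(1+k_\varphi/p)^p$. Thus the $p$-th moment of $\|\Pi g\|^2/(1+k_\varphi/p)$ under $\hat{\mathbb P}$ is at most $C^p$. So $\|\Pi g\|$ is tame, and likewise $\|\Pi g'\|$. Also $\|\omega g\|$ and $\|\omega g'\|$ are $\mathcal O(\sqrt{T\log K})$, by (3.3).

Set
$$\tilde{\mathsf r}=\mathsf r+\int\mathsf r,\qquad f=\mathcal K\tilde{\mathsf r},\qquad \mathcal X=\mathcal X(Y_{f,w}).$$
By (3.6), $\|f\|_\infty$ is tame. We have $\omega^{-1/2}\partial_{\mathcal X}v=\mathcal Mg$, where $\mathcal M=\int\omega^{-1/2}\mathcal G\mathcal X\mathcal G\,d\nu$. By (4.3), $\|\mathcal M\|_{HS}$ is tame.

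Both $\mathcal M$ and $\hat\Phi$ depend only on $(H,\Pi g,\Pi g')$. Given these, $(1-\Pi)g$ keeps its Gaussian law under $\hat{\mathbb P}$. Hence $\|\partial_{\mathcal X}v\|_*$ is tame. The same argument applies to $w$, $(\mathcal H-E)v$ and $(\mathcal H-E)w$. Consequently $\eta\,\partial_{\mathcal X}\chi$ is tame.

The argument also applies to $\mathcal X_y=\mathcal X(Y_{\mathsf k_W(\cdot,y),w})$. By (3.5) and (3.6), $\partial_{\mathcal X_y}\tilde{\mathsf r}(y)$ is tame uniformly in $y$.

*Step 3: the main terms.* Take $Y=\Phi Y_{f,w}$. By (4.1),
$$\mathfrak D(Y)=\Phi\,\mathfrak D(Y_{f,w})\big|_{f\text{ fixed}}-K^{-1}\partial_{\mathcal X}\Phi-K^{-1}\Phi\int\partial_{\mathcal X_y}\tilde{\mathsf r}(y)\,dy .$$
The last term has mean $O(T/K)\,\mathbb E\Phi$. By Lemma 5, the first has mean $\mathbb E[\Phi\int\rho_w\mathcal Lf]+o(\mathbb E\Phi)$. For the second,
$$K^{-1}\partial_{\mathcal X}\Phi=\theta\Phi\langle v,\mathcal Xv\rangle+2\theta\Phi\operatorname{Re}\langle\partial_{\mathcal X}v,(\mathcal H-E)v\rangle+\eta^2\chi^{p-1}e^{K\theta\mathcal A}\partial_{\mathcal X}\chi .$$
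The last two summands have mean $O(\sqrt\eta)\,\mathbb E\Phi$, by Step 2 and (5.2). Our choice of $f$ gives
$$\int\rho_w\mathcal Lf-\vartheta\int f\,\Gamma(v,w)=\int\tilde{\mathsf r}\,\mathsf r=\mathcal R .$$
Using (4.3), and the fact that $\mathcal R\ge\epsilon/4$ on the support of $\Phi$, we obtain
$$\mathbb E\,\mathfrak D(Y)=\mathbb E[\Phi\mathcal R]+o(\mathbb E\Phi)\ge(\epsilon/4-o(1))\,\mathbb E\Phi.\tag{5.3}$$

*Step 4: the remainder.* Given $H$, the variable $n(\mathcal G(i)g)_x$ is Gaussian with variance at most $CZ(x)/p$. By Markov's inequality, (4.4) therefore holds for both $g$ and $g'$ outside an event of probability $W^{-AK}$, for every $A$. The derivatives in (4.2) are always at most $e^{CK}W^C(1+\|g\|+\|g'\|)^C$, so the exceptional event contributes $o(\mathbb E\Phi)$.

On (4.4), Lemma 6 and (3.6) bound $\mathcal A$, $f$, the arguments of the cutoffs, and their first three derivatives by $\sigma^C$. In particular, varying one entry changes $\mathcal A$, those arguments and $\chi$ by at most $1/K$. The entries of $w$ and their first three derivatives are at most $\sigma^C/n$. By (5.2), the bound (4.5) applies with $B=\hat\Phi$. Thus $\mathbb E\,\mathfrak D(Y)=o(\mathbb E\Phi)$, contradicting (5.3). ∎

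Put $I(s)=c_\beta s^{5/4}$ and $a=\sqrt{3\kappa}$. Say that a unit vector $u$ is an *$\epsilon$-soliton* if, for some $x_0$,
$$\big\|S\rho_u-\tfrac a2\operatorname{sech}^2(a|\cdot-x_0|)\big\|_1\le\epsilon.$$

**Proposition 8.** Every support pair satisfies $\theta=I'(E)$. Moreover, there is $\alpha_0>0$ with the following property. For each $\epsilon>0$ there is $\alpha>0$ such that, for large $W$ and outside an event of probability at most $e^{-K(J(E)+\alpha)}$:

1. $s_1\le E+\epsilon$ and $s_2\le E-\alpha_0$;
2. if $s_1\ge E-\alpha$, then $u_1$ is an $\epsilon$-soliton and $|\int\Gamma(u_1,u_1)-2\kappa/\vartheta|\le\epsilon$.

*Proof.* Since $\theta>0$, we have $J(E+\epsilon)>J(E)$. So the event $s_1>E+\epsilon$ is exceptional, whereas
$$\mathbb P(|s_1-E|\le\epsilon)\ge e^{-K(J(E)+o(1))}.\tag{5.4}$$

*The gap.* We have $\int\Gamma(v,w)=\langle vv^*,ww^*\rangle_S$, where $\langle A,B\rangle_S=\ell\sum S_{xy}A_{xy}\bar B_{xy}$. Put $\Gamma_0=2\kappa/\vartheta$. Proposition 7 with $\epsilon=1/400$ gives $\alpha_0$ such that
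$$|\langle vv^*,ww^*\rangle_S-\Gamma_0|\le\Gamma_0/20$$
for all unit $v,w$ in the corresponding subspace. Any difference of two such rank-one projections therefore has squared $S$-norm at most $\Gamma_0/5$.

Suppose the subspace contains an orthonormal pair $v,w$. Each of
$$vv^*-ww^*,\qquad vw^*+wv^*,\qquad i(vw^*-wv^*)$$
is such a difference; omit the last if $\beta=1$. The squared moduli of their $(x,y)$ entries sum to at least $|v_xv_y|^2$. Hence $\frac{19}{20}\Gamma_0\le\frac35\Gamma_0$, which is false. This proves 1.

*The profile.* By (2.5), outside an event of probability $e^{-K(J(E)+1)}$,
$$\mathcal Z+\sum_{D\ge0}e^{D/4}\|\mathcal T-\mathcal T_D\|\le C.\tag{5.5}$$
Consider any sequence of realisations satisfying (5.5), with $s_1\to E$, $s_2\le E-\alpha_0$ and $\mathcal R(u,u)\to0$, where $u=u_1$. Such sequences exist by (5.4) and Proposition 7. It suffices to prove, along a subsequence of each, that $\vartheta=2a$ and that $u$ is an $o(1)$-soliton.

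Put $\rho=\rho_u$, $q=\vartheta S\rho$, $\mu=\vartheta\rho q$ and $\tilde q=\mathcal K\mu$. The condition $\mathcal R\to0$ says that
$$\|q-\tilde q\|_2\to0,\qquad \int\mu\to2\kappa\vartheta .$$
Since $S\le CS^2$ entrywise, $\int\mu\le C\|q\|_2^2$. Hence $\max\tilde q\ge\|\tilde q\|_2^2/\int\tilde q\ge c$.

Centre the circle at a maximum of $\tilde q$, and pass to a subsequence with $\mu\to\mu_\infty$ vaguely. Then $\tilde q=\mathsf k*\mu+o(1)$ uniformly. So $\tilde q\to Q:=\mathsf k*\mu_\infty$ locally uniformly, and $Q(0)=\max Q>0$. Also $q\to Q$ in $L^2_{\rm loc}$, and hence $\vartheta\rho\to Q$ vaguely.

We have $\max Z\le n^{2/K}\mathcal Z$. The oscillation of $q$ on a cell is thus at most $C(Kn/W)\max Z=o(1)$. The oscillation of $\tilde q$ on a cell is also $o(1)$. By (3.4),
$$\int\rho\,|q-\tilde q|\le\|\bar\rho\|_2\|q-\tilde q\|_2+o(1)\to0 .$$
Therefore $\mu_\infty=Q^2dx$. It follows that $-\frac16Q''+2\kappa Q=Q^2$, with $Q,Q'\to0$ at infinity. Conservation of energy gives $Q(0)=3\kappa$. Since $Q'(0)=0$,
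$$Q(x)=a^2\operatorname{sech}^2(ax).$$

It remains to exclude loss of mass. By the gap, $uu^*$ is within $e^{-cj}$ in norm of $\big((\mathcal T+C)/(\tau(s_1)+C)\big)^j$. Replacing $\mathcal T$ by $\mathcal T_D$ costs at most $C^je^{-D/4}$ and gives a matrix of range $jD\ell$.

Let $B=\{|x|\le\ell\}$ and $B'=\{|x|>(jD+1)\ell\}$, as sets of lattice sites. Then
$$\|P_Bu\|\,\|P_{B'}u\|\le e^{-cj}+C^je^{-D/4},\qquad\|P_Bu\|\ge c.$$
Taking $j$ and then $D$ large shows that $\rho$ is tight. Thus $\|q-Q\|_1\to0$ and $\vartheta=\int Q=2a$. Equivalently, $\theta=\beta\sqrt3E^{1/4}=I'(E)$. ∎

## 6. The rate function

**Lemma 9.** $J(0+)=0$.

*Proof.* The number of rooted one-face cubic orientable maps of genus $\mathsf g$ is [WL]
$$\frac{2(6\mathsf g-3)!}{12^{\mathsf g}\,\mathsf g!\,(3\mathsf g-2)!}.$$
With $k=2\mathsf g$, this is at least $(ck)^k$. Attach a pendant edge to the middle of the root edge. The resulting maps have $2k$ vertices and $3k-1$ edges.

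Fix a large $R$. Put $l=\lfloor Rn\rfloor$, choose an even $k\sim C_2R^{-5/2}K$, and put $m=2l(3k-1)$. Place the vertices at distinct sites of an interval of length $W\sqrt l$. Realise each edge by a walk of length in $[l,2l]$. By the local limit theorem, the total $S$-weight is at least
$$(ck)^k\,l^{3k-1}(W\sqrt l)^{2k-(3k-1)}\ge 2e^kW/\sqrt l,$$
if the absolute constant $C_2$ is large enough.

For these bridges, (2.1) shows that any specified unwanted coincidence of two sites has probability $O(1/W)$. As $m^2/W\to0$, at least half of the weight comes from injective embeddings.

The face boundary of such an embedding, started at the leaf, is a closed non-backtracking path that uses each of its edges once in each direction. It determines the map and the embedding. Every closed path has non-negative mean, so
$$\sum_{m/2\le j\le m}\mathbb E\operatorname{tr}V_{2j}\ge e^kW/\sqrt l .$$
The polynomial $U_m^4=(\sum_{i\le m}U_{2i})^2$ has non-negative coefficients in the basis $V_{2j}$. They are at least $cm^2$ for $m/2\le j\le m$. Hence $\mathbb E\operatorname{tr}U_m^4\ge m^4e^kK^{-2}$.

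On the other hand, let $\omega_-$ be the analogue of $\omega$ for $-H$. The elementary bounds on $U_m$ give
$$\operatorname{tr}U_m^4\le Cm^4e^{5m\hat\kappa/n}\operatorname{tr}(\omega^2+\omega_-^2).$$
By Cauchy–Schwarz and (3.3), it follows that $\mathbb Ee^{bK\hat\kappa}\ge e^k$, where $b=CR^{-3/2}$.

Suppose $J(0+)>j_0>0$. Then $\mathbb P(\hat\kappa>\epsilon)\le e^{-j_0K}$ for every fixed $\epsilon>0$ and large $W$. By (2.5),
$$e^k\le\mathbb Ee^{bK\hat\kappa}\le e^{bK\epsilon}+e^{-j_0K/2}C^{bK}.$$
Choose $R$ so large that the last term is at most $1$, and then choose $\epsilon$ small. This is a contradiction. ∎

**Proposition 10.** On a short circle, $\mathbb P(s_1\ge s)=e^{-K(I(s)+o(1))}$ for every $s>0$.

*Proof.* We show that every subsequential limit $J$ equals $I$. By (2.5), $J(s)\to\infty$ as $s\to\infty$.

Suppose $J(b)<I(b)$. Choose a bounded smooth function $\psi$ on $(0,\infty)$ with $\psi(0+)=0$, $0<\psi'<I'$ and $\psi(b)>J(b)$. Then $J-\psi$ attains a negative minimum at some $E>0$. This gives a support pair with $\theta<I'(E)$, contradicting Proposition 8.

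Suppose $J(b)>I(b)$. By Lemma 9, there is $b'<b$ with $(J-I)(b')<(J-I)(b)$. Choose a smooth $\psi$ on $[b'/2,b]$ with $\psi'>0$, with a large increment on $[b'/2,b']$ and a small one on $[b',b]$. Then $J-I-\psi$ is smaller at $b'$ than at both endpoints. Its interior minimum gives a support pair with $\theta>I'(E)$, again a contradiction. ∎

Thus $(E,I'(E))$ is a support pair for every $E>0$, and Proposition 8 holds along the whole sequence.

## 7. The tail on the scale $1/K$

**Proposition 11.** Let $b=b_W\to E>0$ and $\theta=I'(E)$. On a short circle, for each real $t$,
$$\frac{\mathbb P(s_1\ge b+t/K)}{\mathbb P(s_1\ge b)}\longrightarrow e^{-\theta t}.$$

*Proof.* Let $h$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $G(t)=\mathbb Eh(K(s_1-b)-t)$. Take $\varphi$ equal to $1$ near $E$ and supported above $E-\alpha_0$. Define
$$\Phi=\operatorname{tr}\big[\varphi(\mathcal H)h(K(\mathcal H-b))\big],\qquad Y=\Phi\,\varphi(\mathcal H)^2 .$$

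For every orthonormal basis $(g_i)$ we have $\varphi(\mathcal H)^2=\sum_iY_{1,\varphi(\mathcal H)g_i}$. To evaluate $\mathfrak D(Y)$ at a given $H$, hold the basis fixed at an eigenbasis of that $H$. Only $k_\varphi$ terms contribute. Lemma 5, (4.1) and (4.3) show that $\mathfrak D(Y)=\mathcal O(K^C)$. By Hölder's inequality, the exceptional event of Proposition 8 contributes $o(G(0))$ to its mean.

Outside that event only $u_1$ contributes. Since $\mathcal L1=2\kappa$,
$$\mathfrak D(Y)=\big(2\kappa+O(\epsilon+\mathcal Y)\big)h-\big(2\kappa/\theta+O(\epsilon)\big)h',$$
with $h$ and $h'$ evaluated at $K(s_1-b)$.

Next we bound (4.2). The complement of (4.4), with $g=0$, is negligible as before. On (4.4), a varied matrix is at most $\mathcal H+\sigma^CW^{-1/2}\omega^{-1}$. So $Y$ vanishes throughout the variation unless $s_1\ge b-2/K$. Lemma 6 and the formula $\partial_\Delta\operatorname{tr}F(\mathcal H)=\operatorname{tr}(\Delta F'(\mathcal H))$ give (4.5) with $B=\mathbf 1(s_1\ge b-2/K)$.

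Since $\epsilon$ is arbitrary, we obtain at $t=0$
$$-G'(t)=\theta G(t)+o(G(t-3)).\tag{7.1}$$
The sequence $b\to E$ was also arbitrary, so (7.1) holds along every sequence $t=o(K)$.

Let $t_1$ be bounded, and let $t_*$ maximise $e^{(\theta+1)t}G(t)$ over $t\le t_1$. The function $(\theta+1)s-I(s_+)$ is strictly increasing for $s\le E$, so Proposition 10 gives $t_*=o(K)$. By maximality, $G(t_*-3)\le CG(t_*)$. Then (7.1) shows that the maximised function has positive derivative at $t_*$. Hence $t_*=t_1$.

It follows that $-G'/G\to\theta$ locally uniformly. Letting $h$ approach a step function completes the proof. ∎

## 8. Proof of Theorem 1

Take $C_0=2/\gamma$, $K=2\lceil\Lambda/2\rceil$ and $E=c_\beta^{-4/5}$. Then
$$I(E)=1,\qquad \theta=I'(E)=\frac5{4E},\qquad \frac N\ell=e^{K+o(K)},\qquad \frac E{n^2}\sim\delta_N,\qquad \frac\ell a\sim\xi_N.$$
Put
$$D=2\lceil\log^2K\rceil,\qquad \varrho=D\lceil D\ell\rceil,\qquad L=100\varrho .\tag{8.1}$$
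The circle of size $L$ is short; denote its law by $\mathbb P_L$. Let $b=\sup\{s:\mathbb P_L(s_1\ge s)\ge L/N\}$ and $b_N=2+b/n^2$. Propositions 10 and 11 give $b\to E$ and
$$\mathbb P_L\big(s_1\ge b+t/(\theta K)\big)\sim e^{-t}L/N.\tag{8.2}$$

*A finite-range filter.* Choose $C_3$ so that $\mathbb P(\|\mathcal T\|>C_3)\le e^{-2K}$ on both circles. Define
$$\pi(s)=\Big(\frac{\tau(s)+C_3}{\tau(b)+C_3}\Big)^D,\qquad \mathcal P=\Big(\frac{\mathcal T_D+C_3}{\tau(b)+C_3}\Big)^D\ge0 .$$
The matrix $\mathcal P$ has range less than $\varrho$, and its row $x$ depends only on entries of $H$ within distance $\varrho$ of $x$.

Put $\varepsilon=e^{-c_1D}$, with $c_1>0$ small. This is smaller than every power of $1/K$. By Proposition 8 and (2.5), outside an event of $\mathbb P_L$-probability $e^{-K(1+\alpha)}$,
$$\|\mathcal P-\pi(\mathcal H)\|\le e^{-D/3},\qquad \lambda_2(\mathcal P)\le\varepsilon,\qquad\|\mathcal P\|\le\varepsilon^{-1/100}.\tag{8.3}$$

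Cut each circle into segments $A_i$ of length $\varrho$. On the long circle, allow one segment of length less than $2\varrho$. A *window* is a union of 20 consecutive segments.

The compression of $\mathcal P$ to a window has the same law as its compression to an equal interval of the short circle. By interlacing and a union bound over $e^{K+o(K)}$ windows, the last two bounds in (8.3) hold in every window with probability $1-o(1)$. As $\mathcal P$ is block tridiagonal, its norm is then at most $3\varepsilon^{-1/100}$. By (2.5), the first bound in (8.3) also holds on the long circle with probability $1-o(1)$.

*Decoupling.* Call $i$ *active* if the diagonal block satisfies $\|\mathcal P_{ii}\|>\varepsilon^{1/2}$. In a window, $\mathcal P$ is within $\varepsilon$ of a rank-one matrix $\psi\psi^*$. Hence
$$\|P_{A_i}\psi\|\|P_{A_j}\psi\|\le\varepsilon\quad\text{when }|i-j|\ge2.$$
So the active indices form isolated singletons or adjacent pairs. By positivity, every block with an inactive index has norm at most $\varepsilon^{1/4-1/200}$.

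Call $i$ *leading* if it is active and $i-1$ is not. Let $(\mu_i,\psi_i)$ be the top eigenpair of $\mathcal P$ compressed to $A_i\cup A_{i+1}$. On either circle, on the events above,
$$\Big\|\pi(\mathcal H)-\sum_{i\text{ leading}}\mu_i\psi_i\psi_i^*\Big\|\le\varepsilon^{1/5},\tag{8.4}$$
and these vectors $\psi_i$ have disjoint supports.

If $i$ is leading and $\mu_i\ge\frac12$, define $X_i>0$ by $\pi(X_i)=\mu_i$. Otherwise put $X_i=-\infty$. By (8.4) and Weyl's inequality, the ordered $s_j$ and the ordered $X_i$ agree to within $K^{-10}$ above the level $b-K^{-1/2}$.

*The Poisson limit.* On the short circle the $X_i$ are identically distributed. Outside the exceptional event, at most one of them is finite. Hence (8.2) and Proposition 10 give
$$\mathbb P\big(\theta K(X_i-b)\ge t\big)\sim e^{-t}\varrho/N,\qquad \mathbb P(X_i>-\infty)\le e^{-K+o(K)},$$
$$\mathbb P(X_i>-\infty,\ X_j>-\infty)\le e^{-K(1+\alpha)}\qquad(0<|i-j|\le5).$$
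The variable $X_i$ depends only on entries in $A_{i-2}\cup\dots\cup A_{i+2}$. So these estimates transfer to the long circle. The $O(1)$ indices near the irregular segment have $X_i=-\infty$ with probability $1-o(1)$.

The Chen–Stein theorem [AGG, Theorem 2] bounds the total variation distance between locally dependent indicators and independent Poisson variables with the same means. The bound is a constant times $\sum p_ip_j+\sum_{i\ne j}p_{ij}$, summed over neighbouring pairs, where $p_i$ and $p_{ij}$ are the individual and joint probabilities. Both sums tend to zero here.

Applying this to the indicators of finitely many disjoint intervals shows that the points $(i\varrho/N,\theta K(X_i-b))$ converge to the Poisson process of intensity $du\,e^{-t}dt$.

*Eigenvectors.* With probability $1-o(1)$, any fixed number of the largest $X_i$ are separated by more than $K^{-2}$. By (8.4), each of the corresponding eigenvectors $u_j$ is within $o(1)$ of its $\psi_i$, up to a phase.

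On the short circle, Proposition 8 shows that the event "$X_i$ is finite and $\psi_i$ is not a $2\epsilon$-soliton" has probability at most $e^{-K(1+\alpha)}$, with $\alpha=\alpha(\epsilon)>0$. This event is local, so a union bound excludes it on the long circle.

Take $x_j$ to minimise the sum in (b). Then (b) holds, and $x_j$ lies within $O(\varrho)=o(N)$ of the corresponding segment. Since $\theta Kn^2\sim5\Lambda/(4\delta_N)$, part (a) follows. ∎

## 9. Proof of Theorem 2

Keep (8.1), now with arbitrary $K\to\infty$ as in §2. Consider a circle whose size $L'$ is any multiple of $L$. Let $\mathcal N(A,t)$ count the eigenvalues of $A$ above $t$, and put
$$d_{L'}(t)=(\ell/L')\,\mathbb E\,\mathcal N(\mathcal T,t).$$
Let $\mathfrak n(t)$ be the expected count for the compression of $\mathcal T_D$ to an interval of length $\varrho$. It does not depend on $L'$. Compressing to alternate intervals gives
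$$\mathbb E\,\mathcal N(\mathcal T_D,t)\ge\frac{L'}{2\varrho}\,\mathfrak n(t).$$

For an upper bound, view $\mathcal T_D$ as block tridiagonal with blocks of length $\lceil D\ell\rceil$, and let $B$ be its off-diagonal part. Let $\mathcal T^{(i)}$ be obtained by deleting the couplings with index $i$ modulo $D$. Then
$$\mathcal T_D=D^{-1}\sum_{i=1}^D\mathcal T^{(i)}+D^{-1}B,\qquad \operatorname{tr}B^K\le2^K\operatorname{tr}\mathcal T_D^K .$$
The min–max principle and (2.4) give, for fixed $\epsilon>0$,
$$\mathbb E\,\mathcal N(\mathcal T_D,t+\epsilon)\le\frac{DL'}\varrho\,\mathfrak n(t)+\frac{L'}\ell\Big(\frac C{D\epsilon}\Big)^K .$$
Also by (2.4), the expected number of eigenvalues of $\mathcal T-\mathcal T_D$ of modulus above $\epsilon$ is at most $(L'/\ell)(Ce^{-D/2}/\epsilon)^K$. Combining these bounds, for any two such sizes $L',L''$ and every fixed $A$,
$$d_{L'}(t+3\epsilon)\le2D\,d_{L''}(t)+e^{-AK}.\tag{9.1}$$

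On the short circle, the number of positive $s_j$ is at most $Ce^{2\hat\kappa}\operatorname{tr}\omega^2=\mathcal O(KT)$. Proposition 10 and Hölder's inequality therefore give $d_L(\tau(s))=e^{-K(I(s)+o(1))}$. By (9.1) and the continuity of $I$,
$$\frac\ell{L'}\,\mathbb E\#\{j:s_j>s\}=e^{-K(I(s)+o(1))},\tag{9.2}$$
uniformly in $L'$ and locally uniformly in $s>0$.

For each large even $K$, choose $x_K\sim K^{4/5}$ such that $\sigma_\beta$ is continuous at $-x_K$. By (1.1), we can choose $W\ge K^{1/\gamma}$ and a multiple $N$ of $L$ such that
$$\Big|\frac{W^{6/5}}N\,\mathbb E\#\{j:\lambda_j>2+x_KW^{-4/5}\}-\sigma_\beta(-x_K)\Big|\le e^{-K^2}.$$
The threshold corresponds to $s=x_K/K^{4/5}\to1$, and $W^{6/5}=K^{1/5}\ell$. So (9.2) gives
$$\log\sigma_\beta(-x_K)\sim-c_\beta K\sim-c_\beta x_K^{5/4}.$$
Monotonicity of $\sigma_\beta$ extends this to all $x\to\infty$. ∎
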